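# The Sum Product Exponent Two in Prime Fields, with Boundedly Many Summands

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

For a set $A$ in the prime field $F_p$, write
$$kA=\{a_1+\dots+a_k: a_i\in A\},\qquad AA=\{ab:a,b\in A\}.$$

The sum product problem asks for lower bounds on $\max(|A+A|,|AA|)$, and the exponent originally hoped for was $2$. The first power gain in $F_p$ is due to Bourgain, Katz and Tao [BKT]. For $|A|<p^{1/2}$, Garaev [G] obtained the exponent $15/14$, Katz and Shen [KS] obtained $14/13$, and Mohammadi and Stevens [MS] obtained $5/4$. Lewko [L] recently reached $49/38$ for $|A|\le p^{1/3}$. On the other hand, Bloom, Sawin, Schildkraut and Zhelezov [BSSZ] have shown that the exponent $2$ is false, both in $\mathbb R$ and in $F_p$.

We prove that the exponent $2$ becomes correct once a bounded number of summands is allowed, with the product set left as it is. For every $\epsilon>0$ there are $k$ and $c>0$ such that
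$$\max(|kA|,|AA|)\gtrsim_\epsilon |A|^{2-\epsilon}\qquad\text{whenever } |A|\le p^{c}.$$
More precisely, either $|AA|\gtrsim|A|^{2-\epsilon}$, or $|kA|$ exceeds any power of $|A|$ fixed in advance (Theorem 3.4). The exponent $2$ is best possible. The number $k$ must depend on $\epsilon$: by Plünnecke's inequality, the sets of [BSSZ, Corollary 1.3], reduced modulo suitable large primes, force $k\gtrsim1/\epsilon$.

The result comes from an energy estimate (Theorem 3.3). If $|P+P|\le K|P|$ and $|P|\le p^{c(\epsilon)}$, then in *every* subset $A$ of $P$, however sparse, the equation $ad=bc$ has
$$\lesssim_\epsilon K^{C(\epsilon)}|P|^\epsilon|A|^2$$
solutions. Both statements hold in every field of characteristic $p$, and in characteristic zero with no size restriction.

The closest earlier results are the following. Over $\mathbb R$, the case $A=P$ is the "few sums, many products" theorem of Elekes and Ruzsa [ER] and Solymosi [S]. For progressions of bounded rank in characteristic zero, the estimate follows from Chang's divisor bound [C], which Kerr, Mello and Shparlinski [KMS] transfer to $F_p$ in a range depending on the rank. Unbounded growth of $\max(|kA|,|A\cdots A|)$, where the products are iterated too, is known for integers [BC] and for reals [M], [GGMT].

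The proofs in [C], [BC] and [M] use arithmetic in number fields, which $F_p$ lacks. We build a substitute out of sumset sizes. Excess energy produces a ring of polynomial growth (Lemma 3.1). The growth of this ring defines a height (Lemma 2.1). The height yields a divisor bound (Lemma 2.3), which lowers the degree of growth until a subfield appears (Lemma 3.2). The classical sum product theorem forbids such a subfield.

The argument uses ultraproducts and gives no values for $k$ and $c$. It does not improve the known exponents for two summands.

## §1 Preliminaries

From now on $p$ is the characteristic of a field $F$, with $p=\infty$ in characteristic zero. We write $X\lesssim Y$ for $X\le CY$, and subscripts record parameters on which $C$ may depend. We put
$$E^\times(A)=|\{(a,b,c,d)\in A^4: ad=bc\}|.$$

We quote two results from additive combinatorics.

* **Plünnecke's inequality** [TV]. If $|P+P|\le K|P|$, then $|mP-nP|\le K^{m+n}|P|$.
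* **The sum product theorem.** There is $c_0>0$ such that $\max(|X+X|,|XX|)\gtrsim|X|^{1+c_0}$ for all finite $X\subset F$ with $|X|<p^{1/2}$. For $F_p$ this is [G] or [KS]. For general fields see [L].

### Coarse dimension

Until Theorem 3.3 we fix fields $F_n$ of characteristic $p_n$ and finite sets $P_n\subset F_n$ with
$$|P_n|\to\infty,\qquad |P_n+P_n|\le|P_n|^{1+1/n},\qquad |P_n|^n\le p_n. \tag{1.1}$$
Let $\mathbb F$ and $P$ be their ultraproducts along a nonprincipal ultrafilter $\mathcal U$. An internal set $X=\prod_{\mathcal U} X_n$ has dimension
$$\delta(X)=\lim_{\mathcal U}\frac{\log|X_n|}{\log|P_n|}.$$
A countable intersection of internal sets is called *type-definable*. Its dimension is the infimum of the dimensions of the internal sets containing it. *Compactness* means that countably many such sets have a common point if every finite subfamily does.

We use Hrushovski's calculus for $\delta$, as presented in [BB, §2]. We work in a countable language, which we enlarge whenever we need to name further internal sets. For a tuple $a$ and a countable set $B$, let $\delta(a/B)$ be the dimension of the type of $a$ over $B$. We identify a type with its set of realizations. The language can always be chosen so that the following hold.

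(a) $\delta(a,b/B)=\delta(a/B,b)+\delta(b/B)$.

(b) A nonempty set $S$, type-definable over $B$, contains a *generic* element $a$, meaning that $\delta(a/B)=\delta(S)$.

(c) If $S_y$ are the fibers of a set type-definable over $B$, then $\{y:\delta(S_y)\ge\alpha\}$ is type-definable over $B$. In particular $\delta(S_y)$ depends only on the type of $y$ over $B$.

### Modules

Let $G,H$ be type-definable additive subgroups of $\mathbb F$ of finite dimension. By (a) and (b),
$$\delta(G+H)+\delta(G\cap H)=\delta(G)+\delta(H).$$
Put $[G:H]=\delta(G+H)-\delta(H)$. Exactly as for vector spaces,
$$[G:H]\le[G:G']+[G':H],\tag{1.2}$$
and both $[G+G':H+H']$ and $[G\cap G':H\cap H']$ are at most $[G:H]+[G':H']$. We write $G\preceq H$ if $[G:H]=0$, and $G\sim H$ if also $H\preceq G$.

Let $\mu$ be the nonstandard integer given by $\lfloor\min(\sqrt n,\log|P_n|)\rfloor$. Let $\mathbb S$ consist of the nonstandard integers $j$ with $|j|^k<\mu$ for every standard $k$. It is an uncountable type-definable subring of $\mathbb F$ with $\delta(\mathbb S)=0$. We call its elements *scalars*.

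A *module* is a type-definable additive subgroup $G$ of finite dimension with $jG\preceq G$ for all $j\in\mathbb S$. For $j\ne0$ this gives $jG\sim G$. Dilates, finite sums and countable intersections of modules are modules.

Let $L$ consist of the elements which, for every standard $k$, are sums of at most $\mu^{1/k}$ elements of $\pm P$. This is a group containing $P$ and closed under multiplication by scalars. Plünnecke's inequality and (1.1) give $\delta(L)=1$, so $L$ is a module.

For finite sets $C,D$, the symbols $CD$ and $D^n$ denote product sets. For a module $G$ we put
$$DG=\sum_{y\in D}yG,\qquad y^{-1}G=\{z:yz\in G\}.$$
For an arbitrary set $S$, the notation $S\cdot G\preceq H$ means that $yG\preceq H$ for each $y\in S$. By (c), the set $\{y:yG\preceq H\}$ is type-definable. It is a group closed under multiplication by scalars.

**Lemma 1.1.** *Let $G,H,Y$ be modules.*

(i) *If $H\cdot G\preceq Y$, then $\{g\in G:gH\preceq Y\}\sim G$.*

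(ii) *If $d=\sup\{\delta(DG):D\subset S\text{ finite}\}<\infty$, there is a module $\langle SG\rangle$ of dimension $d$ with $S\cdot G\preceq\langle SG\rangle$.*

*Proof.* (i) Take $y$ generic in $H$, and then $g$ generic in $G\cap y^{-1}Y$ over $y$. The pair has dimension $\delta(H)+\delta(G)$. So $g$ is generic in $G$, and $y$ is generic in $H$ over $g$. Since $y\in H\cap g^{-1}Y$, we have $gH\preceq Y$.

(ii) Choose increasing finite sets $D_n\subset S$ such that the dimension of $G_n=D_nG$ tends to $d$. Write $G_n=\bigcap_mX_{n,m}$ with the $X_{n,m}$ internal, symmetric and decreasing in $m$. For $m'$ large, the set $X=X_{n,m'}$ satisfies
$$\delta(2^nX)\le d+1/n,\qquad \delta(X\cap X_{i,m})\ge\delta(G_i)\quad(i,m\le n),$$
where $2^nX$ is the iterated sumset. Diagonalizing, we get a symmetric internal set $X\ni0$ and an infinite integer $\nu$ with $\delta(2^\nu X)\le d$ and $\delta(X\cap G_i)=\delta(G_i)$ for all $i$.

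The group $G'=\bigcap_n2^{\nu-n}X$ has dimension $d$, and $G_n\preceq G'$ for all $n$. For $y\in S$ and $j\in\mathbb S$, both $[yG:G']$ and $[jG':G']$ are at most $d-\delta(G_n)$ for every $n$. Hence both vanish. ∎

Since $[\langle SG\rangle:DG]$ can be made arbitrarily small, relations $\preceq$ valid for all the modules $DG$ pass to $\langle SG\rangle$. For example, $S\cdot\langle S^iG\rangle\preceq\langle S^{i+1}G\rangle$.

The next lemma is a form of Plünnecke's inequality. Its proof follows Petridis [P].

**Lemma 1.2.** *Suppose $S\cdot Z_0\preceq Z_1$ for modules $Z_0,Z_1$ with $\delta(Z_0)>0$. Then there is a module $Z$ with $\delta(Z)>0$ such that $\langle S^iZ\rangle$ exists for every $i$.*

*Proof.* Put $f(X)=\delta(\langle SX\rangle)-K\delta(X)$, with $K$ so large that $f(Z_0)<0$. This function is invariant under dilation and satisfies
$$f(X+X')+f(X\cap X')\le f(X)+f(X').$$
Choose modules $Z_0=X_1\supset X_2\supset\cdots$ with $f(X_{n+1})\le f(X_n)$ and $f(X_{n+1})\le\inf_{X\subset X_n}f(X)+1/n$. Their intersection $Z$ has $f(Z)\le\lim f(X_n)$. So $f(Z)<0$, and $f(X)\ge f(Z)$ for all submodules $X\subset Z$.

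It follows that $f(X+yZ)\le f(X)$ for all $y$, and hence that $f(CZ)\le0$ for every finite $C$. By induction, $\delta(D^iZ)\le K^i\delta(Z)$ for every finite $D\subset S$. ∎

Next we need an analogue of a lemma of Flanders [F] on linear spaces of matrices.

**Lemma 1.3.** *Let $X,Y$ be modules and $S$ a type-definable additive subgroup of $\mathbb F$. There is $q\in S$ such that $S\cdot(X\cap q^{-1}Y)\preceq Y+qX$.*

*Proof.* By (c) and compactness, some $q\in S$ maximizes $\delta(Y+qX)$. Fix $q'\in S$, and for integers $j\ge0$ put
$$K_j=X\cap(q+jq')^{-1}Y,\qquad T_n=K_1+\dots+K_n.$$
By maximality, $\delta(K_j)\ge\delta(K_0)$. For $z\in K_j$ we have
$$j(q+(n+1)q')z\equiv(j-n-1)qz\pmod Y.$$
Therefore $Y+(q+(n+1)q')T_n\sim Y+qT_n$. The two maps on $T_n$ then have kernels of equal dimension modulo $Y$, that is,
$$\delta(T_n\cap K_0)=\delta(T_n\cap K_{n+1})=\delta(K_{n+1})+\delta(T_n)-\delta(T_{n+1}).$$
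So $[K_0:T_n]\le\delta(T_{n+1})-\delta(T_n)$, which tends to $0$. Since $q'T_n\preceq Y+qX$ for every $n$, we conclude that $q'K_0\preceq Y+qX$. ∎

This allows us to turn an approximate inclusion into an exact one.

**Corollary 1.4.** *Let $N,M_0,\dots,M_3$ be modules with $N\cdot M_i\preceq M_{i+1}$ for $i\le2$. Let $D$ be a finite set with $[M_3:D^3M_0]<\delta(N)$. Then there is $w\ne0$ such that*
$$(wN)\cdot M_2\preceq D^3M_2.$$

*Proof.* By Lemma 1.1(i),
$$Y=\{y\in D^3M_0:yN\preceq D^3M_1\}\sim D^3M_0,\qquad W=\{q\in M_2:qN\preceq M_3\}\sim M_2.$$
Lemma 1.3 gives $q\in W$ such that $N_0=N\cap q^{-1}Y$ satisfies $W\cdot N_0\preceq Y+qN$. We have $\delta(N_0)\ge\delta(N)-[M_3:Y]>0$. By Lemma 1.1(i) again, there is a nonzero $y\in N_0$ with $yW\preceq Y+qN$. Since $y\in N$ and $yq\in Y$,
$$y^2W\preceq yY+(yq)N\preceq D^3M_1.$$
Multiplying by any element of $N$ proves the claim with $w=y^2$. ∎

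The last lemma is a crude form of Green's hyperplane restriction theorem [Gr]. Let $x_1,\dots,x_k\in\mathbb F$, and let $Y_n\subset E_n$ $(n\ge0)$ be modules with
$$E_{n+1}=x_1E_n+\dots+x_kE_n,\qquad x_lY_n\subset Y_{n+1}.$$
A *form* is an integer linear combination of $x_1,\dots,x_k$. Forms are *independent* if their coefficient vectors are. Fix $t\ge1$, and for forms $y_1,\dots,y_i$ put
$$e(y_1,\dots,y_i;n)=[E_n:Y_n+y_1E_{n-1}+\dots+y_iE_{n-1}],$$
$$\Sigma(y_1,\dots,y_i)=\sum_{\tau=1}^t\tau^ie(y_1,\dots,y_i;t+\tau).$$

**Lemma 1.5.** *For every $i\le k$ and $\theta>0$ there are forms $y_1,\dots,y_i$ with*
$$\Sigma(y_1,\dots,y_i)\lesssim_k\theta+\sum_{\tau=1}^t[E_{t+\tau}:Y_{t+\tau}].$$

*Proof.* For an independent tuple $\mathbf y$ of length $i<k$, let $\sigma$ be the infimum of $\Sigma(\mathbf y,y)$ over forms $y$ independent of $\mathbf y$. It suffices to show that $\sigma\le C_i\Sigma(\mathbf y)$, with $C_i$ depending only on $i$ and $k$. We use downward induction on $i$. For $i=k-1$ we have $\sigma=0$.

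Let $i<k-1$. Choose $y$ nearly attaining $\sigma$. By induction choose $y'$, independent of $\mathbf y,y$, such that $\Sigma(\mathbf y,y,y')$ exceeds $C_{i+1}\sigma$ by as little as we like. Write $e_0(n)=e(\mathbf y;n)$ and $e_2(n)=e(\mathbf y,y,y';n)$.

Let $z_1,\dots,z_J$ be distinct forms among $y+y',\dots,y+ty'$. For $n>t$ put
$$Y'=Y_n+\sum_{l\le i}y_lE_{n-1},\qquad A_j=Y'+z_1\cdots z_jE_{n-j},\qquad B_j=Y'+z_jE_{n-1}.$$
Since $A_j\subset A_{j-1}\cap B_j$,
$$[E_n:A_j]\ge[E_n:A_{j-1}]+[E_n:B_j]-[E_n:A_{j-1}+B_j].$$
For $l\le j-2$ the forms $z_{l+1},z_j$ have the same rational span as $y,y'$. Multiplication by $z_1\cdots z_l$ therefore shows that $[A_l+B_j:A_{l+1}+B_j]\le e_2(n-l)$. Summing over $l$ and then over $j$, we get
$$\frac1J\sum_{j=1}^Je(\mathbf y,z_j;n)\le\frac{e_0(n)}J+\sum_{l=0}^{J-2}e_2(n-l).$$

Take $n=t+\tau$ and $J=\lceil\gamma\tau\rceil$, where $0<\gamma<1/2$. Average over all choices of the $z_j$, multiply by $\tau^{i+1}$, and sum over $\tau$. A given value $s=\tau-l$ occurs at most $2\gamma s$ times, always with $\tau\le2s$. Hence
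$$\sigma\le\gamma^{-1}\Sigma(\mathbf y)+2^{i+2}\gamma\,\Sigma(\mathbf y,y,y').$$
For $\gamma$ small in terms of $i$ and $C_{i+1}$, this gives $\sigma\le2\gamma^{-1}\Sigma(\mathbf y)$. ∎

## §2 Heights and a divisor bound

In this section we fix a module $Z$ with $\delta(Z)>0$ and a set $\Gamma$ of $r+1\ge2$ elements, one of which is $1$. Then
$$\delta(\Gamma^nZ)\le(n+1)^r\delta(Z).$$
Put $R_c=\{y:yZ\preceq\Gamma^cZ\}$. The union $R$ of the sets $R_c$ is a ring containing $\mathbb S$. Let $\mathcal K$ be its field of fractions.

Call a sequence of modules $X=(X_n)_{n\ge0}$ *admissible* if there are $c$ and a nonzero $y\in R$ with
$$y\Gamma^{n-c}Z\preceq X_n\preceq y^{-1}\Gamma^{n+c}Z\qquad(n\ge c).$$
Here $y$ may be replaced by any nonzero multiple of it in $R$, at the cost of increasing $c$. So admissible sequences are closed under termwise sums, termwise intersections and dilation by $\mathcal K^*$. Let $\mathbf Z=(\Gamma^nZ)$, and define the real number
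$$\ell(X)=\lim_{T\to\mathcal U}T^{-r}\sum_{n\le T}\big(\delta(X_n)-\delta(\Gamma^nZ)\big).$$
The function $\ell$ is monotone and invariant under dilation, and
$$\ell(X+X')+\ell(X\cap X')=\ell(X)+\ell(X').$$
Shifting any admissible sequence by $c$ places changes $\ell$ by at most $c\delta(Z)$. Consequently, uniformly in finite nonempty $C\subset\mathcal K^*$,
$$\ell(CX)=\ell(C\mathbf Z)+O_X(1),\tag{2.1}$$
$$\ell(C'C\mathbf Z)\le\ell(C\mathbf Z)+c\delta(Z)\quad\text{for finite nonempty }C'\subset R_c\setminus\{0\}.\tag{2.2}$$

The *height* of a finite set $D\subset\mathcal K$ containing a nonzero element is
$$h(D)=\limsup_{T\to\infty}\frac{\ell(D^T\mathbf Z)}T.$$
It is nonnegative, monotone, and invariant under dilation. It is finite, because $h(D)\le c\delta(Z)$ for $D\subset R_c$. Since $\ell(D^T\mathbf Z)$ increases with $T$, we have $h(D^n)=nh(D)$. Adjoining to $D$ a linear combination of its elements, with coefficients in the fraction field of $\mathbb S$, does not change $h(D)$.

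The next lemma shows that $h$ behaves like the height on a function field with infinitely many constants. Compare the axioms in [BDHS].

**Lemma 2.1.** (i) *We have $h(DC)=h(D)+h(C)$.*

(ii) *If $D=\{z,y_1,\dots,y_n\}$ with $z\ne0$, there are scalars $j_2,\dots,j_n$ with*
$$h(\{z,\ y_1+j_2y_2+\dots+j_ny_n\})=h(D).$$

*Proof.* We first prove (i) for $D=\{1,u\}$ with $u\ne0$. Put $g(X)=\ell(DX)-\ell(X)\ge0$, and let $g_*$ be its infimum over admissible $X$. We have $g(X+X')+g(X\cap X')\le g(X)+g(X')$. Adding dilates of $X$ one at a time, we obtain
$$g(\Lambda X)\le g_*+|\Lambda|(g(X)-g_*)\tag{2.3}$$
for finite $\Lambda\subset\mathcal K^*$. Also $D^{i+1}X=D^iX+u^{i+1}X$ and $u^iX\subset D^iX$, so $g(D^iX)\le g(X)$. Thus
$$Tg_*\le\ell(D^TX)-\ell(X)\le Tg(X).\tag{2.4}$$
Taking $X=C^T\mathbf Z$ gives $h(DC)\ge h(C)+g_*$.

For the reverse inequality we may assume that $C\subset R_c\setminus\{0\}$. Let $k=|C|$. Fix $m>k$ and an admissible $X$ with $g(X)\le g_*+m^{-k-1}$. For large $T$, put $s=\lfloor T/m\rfloor$ and $\Lambda=\{y^s:y\in C\}^{m-k}$. Then
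$$|\Lambda|\le m^k,\qquad C^T=\Lambda C^{T-(m-k)s},\qquad T-(m-k)s\le kT/m+m.$$
Using (2.2) and (2.1), and then (2.4) and (2.3), we get
$$\begin{aligned}\ell(D^TC^T\mathbf Z)&\le\ell(D^T\Lambda X)+ck\delta(Z)T/m+O_{X,m}(1)\\&\le\ell(\Lambda X)+T(g_*+1/m)+ck\delta(Z)T/m+O_{X,m}(1).\end{aligned}$$
Moreover $\ell(\Lambda X)\le\ell(C^T\mathbf Z)+O_X(1)$. Letting $T$ and then $m$ tend to infinity gives $h(DC)=h(C)+g_*$. The case $C=\{1\}$ shows that $g_*=h(D)$.

We now prove (i) and (ii) together by induction on $n$, the case $n=1$ being done. For a scalar $j$ let
$$D_j=\{z,y_1,\dots,y_{n-2},\,y_{n-1}+jy_n\}.$$
Take $J$ distinct scalars. For $i<J$, Lagrange interpolation shows that the products of $i$ of the elements $y_{n-1}+jy_n$ span all monomials of degree $i$ in $y_{n-1},y_n$. Hence the span of $\prod_jD_j$ contains $zD^{J-1}$. By induction,
$$(J-1)h(DC)\le h\Big(C^{J-1}\prod_jD_j\Big)=(J-1)h(C)+\sum_jh(D_j).\tag{2.5}$$
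Since $h(D_j)\le h(D)$, letting $J\to\infty$ gives $h(DC)\le h(D)+h(C)$.

With $C=\{1\}$, inequality (2.5) says that $\sum_j(h(D)-h(D_j))\le h(D)$. As $\mathbb S$ is uncountable, $h(D_j)=h(D)$ for some $j$. Applying the induction hypothesis to this $D_j$ gives (ii), and also $h(DC)\ge h(D_jC)=h(D)+h(C)$. ∎

For an infinite set $S\subset\mathcal K$, let $h(S)$ be the supremum of the heights of its finite subsets. Since $(D\cup C\cup C')D\subset(D\cup C)(D\cup C')$, Lemma 2.1 gives
$$h(D\cup C\cup C')+h(D)\le h(D\cup C)+h(D\cup C').\tag{2.6}$$
This extends to infinite sets by taking suprema. In particular, if $h(S)<\infty$ and $h(S\cup\{y\})=h(S)$ for every $y\in S'$, then $h(S\cup S')=h(S)$.

**Corollary 2.2.** *Let $D=\{u_1,\dots,u_m\}\subset\mathcal K^*$, let $D_I=\{u_i:i\in I\}$, and let $1\le k\le m$. Then*
$$h(D)\le\frac km\big(h(D)+h(D^{-1})\big)+\sum_{|I|=k}\big(h(D)-h(D_I)\big).$$

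*Proof.* Regard
$$C=u_1\cdots u_m\,D^{k+m\binom mk}(D^{-1})^k,\qquad C'=D^m\prod_{|I|=k}D_I^m$$
as sets of Laurent monomials in the $u_i$. For real numbers $\alpha_1\ge\dots\ge\alpha_m$ we have
$$\sum_i(\alpha_i-\alpha_m)\le k(\alpha_1-\alpha_m)+m(\alpha_k-\alpha_m).$$
It follows that the minimum of any linear functional on the exponents of $C$ is at most its minimum on the exponents of $C'$. So the exponents of $C'$ lie in the convex hull of those of $C$.

Each $y\in C'$ therefore has $y^n\in C^n$ for some $n\ge1$. Then $(C\cup\{y\})^n\subset C(C\cup\{y\})^{n-1}$, and so $h(C\cup\{y\})=h(C)$. By (2.6), $h(C')\le h(C)$. Expanding both sides with Lemma 2.1 gives the claim. ∎

Call a type-definable set $U\subset\mathbb F^*$ a *divisor set* if
$$\delta(U)>0,\qquad U\subset aL,\qquad U^{-1}\subset bL$$
for some $a,b$. Nonzero dilates of divisor sets are divisor sets, and so are their type-definable subsets of positive dimension. The following lemma is our divisor bound.

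**Lemma 2.3.** *Every divisor set $U\subset R_c$ contains a divisor set of height zero.*

*Proof.* Fix a language naming $\Gamma,Z,U,L,\mathbb S,a,b$. By (c), the height of a tuple depends only on its type.

We first bound the height of the inverses. Take $m>1/\delta(U)$ and a generic tuple $(u_1,\dots,u_m)$ of elements of $U$. By Lemma 2.1(ii) there is a scalar combination $x\in bL$ of the $u_i^{-1}$ with
$$h(\{1,x\})=h(\{1,x,u_1^{-1},\dots,u_m^{-1}\}).$$
Since $\delta(x)\le1$, we have $\sum_i\delta(u_i/x)\ge m\delta(U)-1>0$. So the type $U_0$ of some $u_i$ over $x$ has positive dimension. By (2.6), $h(U_0^{-1})\le h(\{1,x\})$. Put
$$N=aL\cap R_c,\qquad H=h(N)+h(U_0^{-1})<\infty.$$

For $S\subset N$ containing a nonzero element, define
$$\overline S=\{y\in N:h(S\cup\{y\})=h(S)\}.$$
One may think of $\overline S$ as the set of multiples of the greatest common divisor of $S$. By (2.6) it has height $h(S)$, and it is a group closed under multiplication by scalars. If $S\subset S'$, then $\overline S\subset\overline{S'}$, with equality when $h(S)=h(S')$.

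If $S$ is type-definable over $B$, then $\overline S$ is a union of types over $B$. Let $\delta(\overline S)\in[0,1]$ be the supremum of their dimensions. By (b), this does not change when $B$ is enlarged.

We claim that for every type $V_0\subset U_0$ and every $\eta>0$, some extension $V$ of $V_0$ to a larger parameter set satisfies
$$\delta(V)\ge\delta(V_0)-\eta,\qquad h(V)\le\eta.\tag{2.7}$$
The lemma follows by applying this repeatedly, with values of $\eta$ whose sum is less than $\delta(U_0)$, and intersecting.

To prove the claim, put $\lambda=\eta/(2+H)$. Choose integers $k\ge2/\lambda$ and $m\ge\max(k,4kH/\eta)$, and put
$$\beta=\frac\eta{4\binom mk},\qquad\theta=\min(\lambda,\lambda\beta/3).$$
Among the extensions of $V_0$, choose $V$, over a set $B$, for which
$$\Phi(V)=\delta(V)-\lambda\delta(\overline V)-\lambda h(V)$$
is within $\theta$ of its supremum. Comparison with $V_0$ gives the first inequality in (2.7).

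Suppose that $h(V)>\eta$. Take a generic $m$-tuple of elements of $V$ over $B$. It has a subtuple $D$ of length $k$ with
$$h(D)\le h(V)-\beta.$$
This is clear if the $m$-tuple has height at most $\eta/2$, and otherwise it follows from Corollary 2.2. Put $G=\overline D\subset\overline V$ and $\Delta=\delta(\overline V)-\delta(G)\ge0$.

Choose $z_1,g\in G$ with $z_1\ne0$ and $\delta(z_1,g/B,D)\ge2\delta(G)-\theta$. By Lemma 2.1(ii), we can add to $g$ a scalar combination of $D$ to get $z_2\in G$ with $h(\{z_1,z_2\})=h(D)$. The pair $z=(z_1,z_2)$ thus determines $G=\overline{\{z_1,z_2\}}$. Since scalars have dimension zero,
$$\delta(z/B,D)\ge2\delta(G)-\theta.$$
On the other hand $\delta(z/B)\le2\delta(\overline V)$. So by (a),
$$\delta(D/B,z)\ge k\delta(V)-2\Delta-\theta.$$

The loss $2\Delta$ is shared among the $k$ entries of $D$. Hence the type $W$ of one of them over $B,z$ has $\delta(W)\ge\delta(V)-\lambda\Delta-\theta$. Since $G$ is a union of types over $z$, we have $W\subset G$. Therefore
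$$\delta(\overline W)\le\delta(\overline V)-\Delta,\qquad h(W)\le h(V)-\beta.$$
Together these give $\Phi(W)\ge\Phi(V)+\lambda\beta-\theta\ge\Phi(V)+2\theta$, contrary to the choice of $V$. ∎

## §3 The sum product estimate

In this section we show that excess energy leads to a divisor set in a ring of the kind studied in §2, and that no such ring contains one.

**Lemma 3.1.** *Suppose $U$ is a divisor set with $\delta(L\cap uL)>0$ for all $u\in U$. Then there are a divisor set $U'$, a finite set $\Gamma\ni1$ and a module $Z$ with $\delta(Z)>0$ such that $U'\cdot Z\preceq\Gamma^3Z$.*

*Proof.* Name $U$, $L$ and an element $a$ with $U\subset aL$. By Ramsey's theorem and compactness there is an indiscernible sequence $u_0,u_1,\dots$ in $U$, any $n$ terms of which have dimension $n\delta(U)$. For a finite set $I$ of indices, let $C_I=\prod_{i\in I}\{1,u_i\}$. The number $\alpha_n=2^{-n}\delta(C_IL)$ depends only on $n=|I|$.

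Put $V=L\cap u_0L$. If $0\notin I$, then $C_IV\subset C_IL\cap u_0C_IL$, and so
$$0\le\delta(C_IV)\le2^{n+1}(\alpha_n-\alpha_{n+1}).$$
Thus $\alpha_n$ decreases to a limit, and
$$\delta(C_IV)=o(2^{|I|}).\tag{3.1}$$

We claim that for every $k$ there are disjoint finite sets $I,S$ of positive indices, with $|S|=k$, and a module $T$ of positive dimension, such that
$$T\subset C_IV,\qquad u_iT\subset C_IV\quad(i\in S).$$
For $k=0$ take $T=V$. Given $I,S,T$, take unused indices $i_1,i_2,\dots$, and put $T_0=T$ and $T_n=T_{n-1}+u_{i_n}T_{n-1}$. By (3.1), $\delta(T_n)=o(2^n)$, so $\delta(T_n)<2\delta(T_{n-1})$ for some $n$. Then $T_{n-1}\cap u_{i_n}^{-1}T_{n-1}$ has positive dimension. It serves for $I\cup\{i_1,\dots,i_{n-1}\}$ and $S\cup\{i_n\}$, which proves the claim.

Take $k>1/\delta(U)$ and write $X=C_IV$. The group $\{y\in aL:yT\preceq X\}$ contains $u_i$ for all $i\in S$. Lemma 1.3 gives an element $q$ of this group such that
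$$u_iZ_0\preceq Z_1\quad(i\in S),\qquad\text{where } Z_0=X\cap q^{-1}X,\quad Z_1=X+qX.$$
Since $T\preceq Z_0$, we have $\delta(Z_0)>0$.

The module $N=\{y\in aL:yZ_0\preceq Z_1\}$ is type-definable over $B=\{q,u_0\}\cup\{u_i:i\in I\}$. As $\delta(q)\le1$,
$$\sum_{i\in S}\delta(u_i/B)\ge k\delta(U)-1>0.$$
Hence $\delta(U\cap N)>0$.

By Lemma 1.2 there is a module $M_0$ of positive dimension for which the modules $M_i=\langle N^iM_0\rangle$ exist. Choose a finite nonempty $D\subset N\setminus\{0\}$ with $[M_3:D^3M_0]<\delta(N)$. Corollary 1.4 gives $(wN)\cdot M_2\preceq D^3M_2$. For any $d\in D$, the lemma holds with $U'=wd^{-3}(U\cap N)$, $\Gamma=d^{-1}D$ and $Z=M_2$. ∎

**Lemma 3.2.** *Let $\Gamma\ni1$ be finite, let $c\ge1$, and let $Z$ be a module with $\delta(Z)>0$. No divisor set $U$ satisfies $U\cdot Z\preceq\Gamma^cZ$.*

*Proof.* Take a counterexample with $|\Gamma|=r+1$ as small as possible. There are two cases.

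Suppose first that $r=0$. Then $S=\{y:yZ\preceq Z\}$ is a type-definable ring containing $U$. Each nonzero element of $S$ is a ratio of two elements of $Z$, so $0<\delta(S)\le2\delta(Z)$. By compactness there are internal sets $X\supset S$ for which $\delta(X+X)$ and $\delta(XX)$ are arbitrarily close to $\delta(S)$. By (1.1), the sum product theorem applies to internal sets of finite dimension. It gives
$$\max(\delta(X+X),\delta(XX))\ge(1+c_0)\delta(S),$$
a contradiction.

Now suppose that $r\ge1$. We construct a counterexample with a smaller $\Gamma$. By Lemma 2.3 we may assume that $h(U)=0$. Let $U\subset aL$, and put
$$M_i=\langle U^iZ\rangle,\qquad N=\{y\in aL:yZ\preceq M_1\}.$$
Then $U\subset N$ and $N\cdot M_i\preceq M_{i+1}$. Choose a finite nonempty $D_0\subset U$ with $[M_3:D_0^3Z]<\delta(N)$, and put $D=D_0^3$ and $W=M_2$. Corollary 1.4 gives $w\ne0$ with
$$(wN)\cdot W\preceq DW.\tag{3.2}$$
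We also have $h(D)=0$ and $DW\preceq\Gamma^{3c}W$. The sequence $\mathbf W=(\Gamma^nW)$ is admissible, because $u^2Z\preceq W\preceq\Gamma^{2c}Z$ for $u\in U$.

Let $\theta>0$ be small. Implied constants below depend only on $r$, $c$ and $|D|$. Since $h(D)=0$, (2.1) gives $\ell(D^T\mathbf W)=o(T)$. So for some $T$ the sequence $X=D^T\mathbf W$ satisfies
$$\ell(DX)-\ell(X)<\theta.$$
Fix $d\in D$, and put $E_n=DX_n$ and $Y_n=dX_n$. By the definition of $\ell$, there are arbitrarily large $t$ with
$$\sum_{n\le2t}[E_n:Y_n]\lesssim\theta t^r.$$
Lemma 1.5 gives forms $y_1,\dots,y_{r-1}$ in the elements of $\Gamma$ such that $e(n)=e(y_1,\dots,y_{r-1};n)$ has average $\lesssim\theta$ over $3t/2<n\le2t$. For large $t$, we can therefore fix $n$ with $e(n-l)\lesssim\theta$ for all $0\le l\le3cr$.

Filter $E_n$ modulo $Y_n$ by the modules $\{y_1,\dots,y_{r-1}\}^lE_{n-l}$, for $l\le3cr$. Each step has codimension $\lesssim\theta$. Every monomial of degree $3cr$ in the $y_i$ is divisible by some $y_i^{3c}$. Hence
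$$\Big[E_n:Y_n+\sum_iy_i^{3c}E_{n-3c}\Big]\lesssim\theta.$$
Also $E_{n-3c}=DX_{n-3c}\preceq X_n$. So if we put
$$\Gamma'=\{d,y_1^{3c},\dots,y_{r-1}^{3c}\},\qquad C=D\cup\Gamma',\qquad V=X_n,$$
then $[CV:\Gamma'V]\lesssim\theta$. Applying this three times, with (1.2), gives
$$[C^3V:\Gamma'^3V]\lesssim\theta.$$
For small $\theta$ the left side is less than $\delta(N)$.

The module $V$ is a finite sum of dilates of $W$, so (3.2) gives $(wN)\cdot C^iV\preceq C^{i+1}V$. Corollary 1.4 now yields $w'\ne0$ with
$$(w'd^{-3}U)\cdot C^2V\preceq(d^{-1}\Gamma')^3C^2V.$$
The set $d^{-1}\Gamma'$ contains $1$ and has at most $r$ elements. This contradicts minimality. ∎

We now return to finite sets.

**Theorem 3.3.** *For every $\epsilon>0$ there is $\eta>0$ with the following property. Let $P$ be a finite subset of a field of characteristic $p\le\infty$, with $|P|\le p^\eta$ and $|P+P|\le K|P|$. Then every $A\subset P$ satisfies*
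$$E^\times(A)\lesssim_\epsilon K^{1/\eta}|P|^\epsilon|A|^2.$$

*Proof.* Quadruples containing $0$ number at most $4|A|^2$, so it suffices to treat sets with $0\notin A$. Suppose the theorem fails for some $\epsilon$. Then for each $n$ there are $A_n\subset P_n$ and $K_n$ with $|P_n|^n\le p_n$, $|P_n+P_n|\le K_n|P_n|$ and
$$E^\times(A_n)>nK_n^n|P_n|^\epsilon|A_n|^2.$$
Since $E^\times(A_n)\le|P_n||A_n|^2$, we have $|P_n|>nK_n^n$. So (1.1) holds.

The number of solutions of $ad=bc$ with given $a,b$ is $|A_n\cap(a/b)A_n|$. Discard the solutions for which this number is below $\frac12|P_n|^\epsilon$. At least $\frac12|P_n|^\epsilon|A_n|^2$ solutions remain, so some pair $(b,c)$ occurs in at least $\frac12|P_n|^\epsilon$ of them.

Let $U_n$ be the set of ratios $a/b=c/d$ arising from this pair. Then
$$|U_n|\ge\tfrac12|P_n|^\epsilon,\qquad U_n\subset b^{-1}P_n,\qquad U_n^{-1}\subset c^{-1}P_n,$$
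and $|P_n\cap uP_n|\ge\frac12|P_n|^\epsilon$ for all $u\in U_n$. The ultraproduct $U$ of the $U_n$ is therefore a divisor set with $\delta(L\cap uL)\ge\epsilon$ for all $u\in U$. Lemma 3.1 now contradicts Lemma 3.2. ∎

**Theorem 3.4.** *For all $\epsilon>0$ and $b\ge1$ there are an integer $k$ and $c>0$ such that every finite nonempty subset $A$ of a field of characteristic $p\le\infty$ satisfies*
$$|kA|\ge\min(|A|^b,p^c)\qquad\text{or}\qquad E^\times(A)\lesssim_{\epsilon,b}|A|^{2+\epsilon}.$$
*In the second case $|AA|\gtrsim_{\epsilon,b}|A|^{2-\epsilon}$. In particular, taking $b=2$, every $A\subset F_p$ with $|A|\le p^{c/2}$ satisfies*
$$\max(|kA|,|AA|)\gtrsim_\epsilon|A|^{2-\epsilon}.$$

*Proof.* Let $c$ be the value of $\eta$ that Theorem 3.3 gives for $\epsilon/(2b)$. Choose an integer $J\ge2b/(c\epsilon)$, and put $k=2^J$.

Suppose that $|kA|<\min(|A|^b,p^c)$. Then for some $i<J$,
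$$|2^{i+1}A|\le|A|^{b/J}|2^iA|.$$
Let $P$ be a translate of the sumset $2^iA$ that contains $A$. Theorem 3.3, with $K=|A|^{b/J}$, gives
$$E^\times(A)\lesssim_{\epsilon,b}|A|^{b/(cJ)}|A|^{\epsilon/2}|A|^2\le|A|^{2+\epsilon}.$$
Finally, $|AA|\ge|A|^4/E^\times(A)$ by the Cauchy–Schwarz inequality. ∎
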